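\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\IR}{\mathbb R}
\newcommand{\IH}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\IT}{\mathbb T}
\newcommand{\IRP}{\mathbb{RP}}
\newcommand{\cC}{\mathcal C}
\newcommand{\area}{\operatorname{area}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title[Uniform gain under handle attachment]{Handle attachment and a uniform gain for the normalized eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that attaching a handle or a cross cap to a closed surface raises the supremum of the $k$-th area-normalized Laplace eigenvalue by at least a positive constant that depends neither on the surface nor on $k$. We also determine the average gain: it is $\pi$ per handle and $\pi/2$ per cross cap. In particular, the supremum of $\lambda_1\cdot\area$ in genus $\gamma$ is asymptotic to $\pi\gamma$. As an application, maximizing metrics of large genus are asymptotically hyperbolic in a weak sense, and the associated minimal surfaces do not fit into spheres of bounded dimension.
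\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(\Sigma,g)$ be a closed connected Riemannian surface, and let
$$
0=\lambda_0(\Sigma,g)<\lambda_1(\Sigma,g)\le\lambda_2(\Sigma,g)\le\dots
$$
be the spectrum of its non-negative Laplacian. We are interested in the way the quantities
$$
\bar\lambda_k(\Sigma,g)=\lambda_k(\Sigma,g)\area(\Sigma,g),\qquad \Lambda_k(\Sigma)=\sup_g\bar\lambda_k(\Sigma,g)
$$
depend on the topology of $\Sigma$. The subject begins with Hersch's theorem $\Lambda_1(\Sph^2)=8\pi$ \cite{hersch}. Yang and Yau \cite{YY} bounded $\Lambda_1(\Sigma_\gamma)$ linearly in $\gamma$, where $\Sigma_\gamma$ is the orientable surface of genus $\gamma$. Finiteness of $\Lambda_k$ for all $k$ is due to Korevaar \cite{korevaar}.

Colbois and El Soufi \cite{CES} showed that attaching a handle does not decrease $\Lambda_k$. The strict inequality matters because, for $k=1$, it implies the existence of maximizing metrics \cite{pet14,MS1}, and these are induced by branched minimal immersions into spheres \cite{nad}. The main theorem of Matthiesen and Siffert \cite{MS} asserts that $\bar\lambda_1$ can be strictly increased by attaching a handle or a cross cap. Their argument was later found to contain a gap (see \cite{pet24,KPS}), and we do not use it. Building on work of Karpukhin, Kusner, McGrath and Stern \cite{KKMS}, Petrides \cite{pet24} proved strict monotonicity under handle attachment for orientable surfaces, also for functionals of higher eigenvalues. Karpukhin, Petrides and Stern \cite{KPS} then proved
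$$
\Lambda_1(\Sigma\#\IT^2)>\Lambda_1(\Sigma),\qquad \Lambda_1(\Sigma\#\IRP^2)>\Lambda_1(\Sigma)
$$
for all $\Sigma$, and left open the case of cross caps for higher eigenvalues. These proofs are by contradiction and give no lower bound for the gain. Our first result covers all eigenvalues and provides such a bound.

\begin{theorem}\label{thm_main}
There is a universal constant $c>0$ with the following property. If $\Sigma$ is any closed surface and $\Sigma'$ is $\Sigma\#\IT^2$ or $\Sigma\#\IRP^2$, then
$$
\Lambda_k(\Sigma')\ge\Lambda_k(\Sigma)+c\qquad\text{for every }k\ge1.
$$
In particular, for every $k$ and every metric $g$ on $\Sigma$ with at most finitely many conical singularities, there is a smooth metric $g'$ on $\Sigma'$ with $\bar\lambda_k(\Sigma',g')\ge\bar\lambda_k(\Sigma,g)+c/2$.
\end{theorem}

By a metric with conical singularities we mean a smooth metric multiplied by a continuous non-negative function with finitely many zeros.

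The constant in Theorem \ref{thm_main} cannot be replaced by a quantity tending to infinity with $k$, since $\Lambda_k(\IRP^2)-\Lambda_k(\Sph^2)=4\pi$ for all $k$ \cite{KNPP1,kar}. Nor can it grow with the genus. In fact, we can compute the average gain exactly. We write $\chi$ for the Euler characteristic.

\begin{theorem}\label{thm_asymp}
There is a universal constant $C$ such that, for every closed surface $\Sigma$, orientable or not, and every $k\ge1$ with $\chi(\Sigma)\le-2k$,
\begin{equation}\label{eq_upper}
\Lambda_k(\Sigma)\le\frac\pi2\,|\chi(\Sigma)|\left(1+\frac{C}{\log^2(|\chi(\Sigma)|/k)}\right).
\end{equation}
Moreover, $\Lambda_k(\Sigma)/|\chi(\Sigma)|\to\pi/2$ as $|\chi(\Sigma)|/k\to\infty$. In particular,
$$
\lim_{\gamma\to\infty}\frac{\Lambda_1(\Sigma_\gamma)}{\gamma}=\pi.
$$
\end{theorem}

Both the existence and the value of this limit were posed as problems in \cite{MS}. The lower bound is known: it comes from the hyperbolic surfaces with $\lambda_1\to1/4$ of Hide and Magee \cite{HM}. What is new is the upper bound. The asymptotic constant $4\pi$ given by the Yang--Yau method was lowered by Karpukhin and Vinokurov \cite{KV}, and then by Ros \cite{ros} to $4(3-\sqrt5)\pi\approx3.056\pi$.

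For a single handle we have the following converse to Theorem \ref{thm_main}.

\begin{theorem}\label{thm_log}
There is a universal constant $C$ such that, for all $\gamma,k\ge1$,
$$
\Lambda_k(\Sigma_{\gamma+1})-\Lambda_k(\Sigma_\gamma)\le C(k+\log\gamma).
$$
\end{theorem}

The proof of Theorem \ref{thm_asymp} also describes the metrics for which \eqref{eq_upper} is almost an equality.

\begin{theorem}\label{thm_stab}
Let $(S_j,g_j)$ be closed surfaces with at most finitely many conical singularities. Suppose that $|\chi(S_j)|/k_j\to\infty$ and $\bar\lambda_{k_j}(S_j,g_j)/|\chi(S_j)|\to\pi/2$. Let $h_j$ be the hyperbolic metric conformal to $g_j$. Then
$$
\frac1{|\chi(S_j)|}\sup_\psi\left|\lambda_{k_j}(S_j,g_j)\int\psi\,dv_{g_j}-\frac14\int\psi\,dv_{h_j}\right|\to0,
$$
where $\psi$ ranges over the Lipschitz functions with $|\psi|\le1$ and $|\nabla\psi|_{h_j}\le1$.
\end{theorem}

\begin{cor}\label{cor_dim}
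For every $N$ there are only finitely many closed surfaces on which some maximizing metric for $\bar\lambda_1$ is induced by a branched minimal immersion into $\Sph^N$ by first eigenfunctions. In particular, the multiplicity of the first eigenvalue of the maximizing metrics tends to infinity with $|\chi|$.
\end{cor}

The case $N=2$ answers another question from \cite{MS}: in large genus no maximizer arises in this way from a branched cover of $\Sph^2$. There this was deduced only for a set of genera of logarithmic growth.

Two natural questions remain open. We do not determine the best constant in Theorem \ref{thm_main}. By Theorem \ref{thm_asymp} it is at most $\pi$ for handles and $\pi/2$ for cross caps, and one may ask whether every single handle or cross cap gains this much. We also do not know whether the logarithm in Theorem \ref{thm_log} can be removed.

\smallskip
\textbf{Outline.}
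In Section \ref{sec_setup} we describe the surgery, state the main technical result and explain the ideas. Section \ref{sec_caps} estimates the Dirichlet energy on the attached pieces, and Section \ref{sec_local} proves the technical result. In Section \ref{sec_disc} we find a place on the surface where it gives a definite gain. Section \ref{sec_upper} contains the upper bounds and is independent of Sections \ref{sec_caps}--\ref{sec_disc}. The main results are deduced in Section \ref{sec_proofs}.

\section{The surfaces $\Sigma_\eps$ and main ideas of the proof}\label{sec_setup}

Throughout, $C$ denotes a universal constant that may change from line to line. We write $D_r\subset\IR^2$ for the open disc of radius $r$ about the origin, and $D=D_1$.

\subsection{Eigenvalues and indices}
We use the reformulation in terms of Schr\"odinger operators from \cite{GNS,KNPP2}. Fix a conformal class $\cC$ on $\Sigma$, and let $\Lambda_k(\Sigma,\cC)$ be the supremum of $\bar\lambda_k$ over the smooth metrics in $\cC$. A non-negative measure $\mu$ is \emph{admissible} if it has bounded density with respect to a smooth metric. We put
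$$
Q_\mu(u)=\int_\Sigma|\nabla u|^2-\int_\Sigma u^2\,d\mu,
$$
where the first integral depends only on $\cC$. Let $\ind\mu$ be the maximal dimension of a subspace of $W^{1,2}(\Sigma)$ on which $Q_\mu$ is negative definite. For an open set $\Omega$, define $\ind(\mu,\Omega)$ in the same way using Lipschitz functions that vanish outside $\Omega$. For pairwise disjoint open sets we have
\begin{equation}\label{eq_add}
\sum_i\ind(\mu,\Omega_i)\le\ind\mu.
\end{equation}
If $g$ is a metric, possibly with conical singularities, then $\mu=\lambda_k(\Sigma,g)\,dv_g$ is admissible, has mass $\bar\lambda_k(\Sigma,g)$, and satisfies $\ind\mu\le k$. The converse is standard, and we prove it in Appendix \ref{sec_app}.

\begin{lemma}\label{lem_index}
If $\mu$ is admissible and $\ind\mu\le k$, then $\mu(\Sigma)\le\Lambda_k(\Sigma,\cC)$.
\end{lemma}

We need two results on the conformal problem. By \cite[Theorem B]{CES},
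\begin{equation}\label{eq_CES}
\Lambda_k(\Sigma,\cC)\ge\Lambda_{k-1}(\Sigma,\cC)+8\pi\qquad(k\ge1),
\end{equation}
where $\Lambda_0=0$. The second result is the existence of conformal maximizers.

\begin{theorem}[\cite{pet14,pet18,KNPP2}]\label{thm_conf}
Either $k\ge2$ and equality holds in \eqref{eq_CES}, or there is a smooth harmonic map $\Phi\colon(\Sigma,\cC)\to\Sph^N$, for some $N$, such that $\mu=|d\Phi|^2dv$ satisfies $\ind\mu\le k$ and $\mu(\Sigma)=\Lambda_k(\Sigma,\cC)$.
\end{theorem}

\subsection{Attaching a handle or a cross cap}
A \emph{conformal disc} is a conformal embedding of $\overline D$ into $\Sigma$. We identify it with its image, and write $\mu=V\,dx$ on it, where $dx$ is Lebesgue measure.

Let $\Gamma$ be one of the two flat surfaces
$$
(\IR^2/2\mathbb Z^2)\setminus D_{1/2},\qquad(\Sph^1\times[-1,1])\big/\big((\theta,s)\sim(\theta+\pi,-s)\big).
$$
The first is a one-holed torus and the second is a M\"obius band. We parametrize $\partial\Gamma$ by $\theta\mapsto\frac12e^{i\theta}$ and by $\theta\mapsto(\theta,1)$, respectively. Given a conformal disc and $0<\eps<1/4$, set
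$$
\Sigma_\eps=(\Sigma\setminus D_\eps)\cup\Gamma,
$$
where $\theta\in\partial\Gamma$ is glued to $\eps e^{i\theta}$. Both sides of the seam are conformally flat cylinders with angular coordinate $\theta$. Hence $\Sigma_\eps$ has a smooth conformal structure. It is diffeomorphic to $\Sigma\#\IT^2$ or $\Sigma\#\IRP^2$, respectively.

\subsection{The main technical result}

\begin{theorem}\label{thm_tech}
There are universal constants $m_0,c_0>0$ with the following property. Let $\mu$ be admissible, and suppose that on some conformal disc its density satisfies
\begin{equation}\label{eq_pinch}
\tfrac34m\le V\le m
\end{equation}
with $0<m\le m_0$. Then, for either choice of $\Gamma$, there are $\eps>0$ and an admissible measure $\mu'$ on $\Sigma_\eps$ such that
$$
\ind\mu'\le\ind\mu,\qquad\mu'(\Sigma_\eps)\ge\mu(\Sigma)+c_0m^3.
$$
\end{theorem}

\subsection{Some ideas in the proofs}
To leading order, the surgery raises the energy of a smooth function $u$ by a multiple of $\eps^2|\nabla u(0)|^2$. This is because $\Gamma$ is more expensive than a disc on the first Fourier mode of the boundary values. For cross caps, the gain on odd modes is also the key point of \cite{KPS}. The contradiction in \cite{pet24,KPS} comes from the fact that a sphere-valued map by eigenfunctions has no critical points where the metric is non-degenerate. We use a local and quantitative dual form of this fact. We construct a function $W$ \emph{of positive integral} such that $\int Wv^2\le|\nabla v(0)|^2$ for all solutions of $\Delta v=Vv$ in $D$. The additional energy then pays for adding a multiple of $\eps^2W$ to the measure. The whole comparison takes place in $D$. Neither $k$, nor multiplicities, nor spectral gaps enter, and this is the source of the uniformity.

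For the upper bound we use the ground states of large balls in $\IH^2$ as test functions, as Cheng \cite{cheng} did for the hyperbolic metric itself. Taking all centers at once gives a map into the unit sphere of $L^2$ whose energy density is at most about $1/4$. Such a map can be tested against every conformal metric. Maps of this kind are familiar from the spherical volume of Besson, Courtois and Gallot \cite{BCG} and from Song's work on harmonic maps into spheres of large dimension \cite{song}, where almost hyperbolic minimal surfaces also appear. Concentration of the measure is handled by the decomposition theorem of \cite{GNY}, in the spirit of \cite{hass}.

\section{Dirichlet energy on the attached pieces}\label{sec_caps}

For a function on a parametrized circle with Fourier series $a_0+\sum_{n\ge1}(a_n\cos n\theta+b_n\sin n\theta)$, put
$$
e_1=\pi(a_1^2+b_1^2),\qquad e_2=\pi\sum_{n\ge2}n(a_n^2+b_n^2).
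$$
These are non-negative quadratic forms, and $e_1+e_2$ is the energy of the harmonic extension to a disc.

\begin{lemma}\label{lem_cap}
There is $\tau\in(0,1/2)$ such that, for both choices of $\Gamma$ and all $u\in W^{1,2}(\Gamma)$,
$$
(1-\tau)\int_\Gamma|\nabla u|^2\ge(1+\tau)e_1(u)+\tau e_2(u),
$$
where $e_1,e_2$ are evaluated on the trace of $u$.
\end{lemma}

\begin{proof}
The trace theorem gives $\int_\Gamma|\nabla u|^2\ge b(e_1+e_2)$ for some $b>0$. By taking a convex combination of the two inequalities, it suffices to prove $\int_\Gamma|\nabla u|^2\ge ae_1$ for some $a>1$.

On the M\"obius band, the harmonic extension of the $n$-th mode has profile $\sinh(ns)$ for odd $n$ and $\cosh(ns)$ for even $n$. Different modes are orthogonal, so we can take $a=\coth1$.

For the torus we use the fundamental domain $[-1,1]^2$. Given a unit vector $e=(\cos\alpha,\sin\alpha)$, define a one-form on $\Gamma$ by
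$$
\omega=d\left(\frac{\langle x,e\rangle}{2|x|^2}\right)\quad\text{for }\tfrac12\le|x|\le1,\qquad\omega=\tfrac12\,d\langle x,e\rangle\quad\text{for }|x|>1.
$$
The two primitives agree on $|x|=1$, and the second form is translation invariant. Thus $\omega$ is weakly closed on $\Gamma$. It restricts to $d\cos(\theta-\alpha)$ on $\partial\Gamma$, and
$$
\int_\Gamma|\omega|^2=\frac{3\pi}4+\frac{4-\pi}4=1+\frac\pi2.
$$
For a suitable $\alpha$, Stokes' theorem and the Cauchy--Schwarz inequality give
$$
\pi e_1(u)=\left(\int_{\partial\Gamma}u\,\omega\right)^2=\left(\int_\Gamma du\wedge\omega\right)^2\le\left(1+\frac\pi2\right)\int_\Gamma|\nabla u|^2.
$$
Since $1+\pi/2<\pi$, this proves the claim.
\end{proof}

\section{Redistributing the measure}\label{sec_local}

In this section $\Delta$ is the non-negative Euclidean Laplacian, $V$ satisfies \eqref{eq_pinch} with $m\le1$, and $\|v\|=\|v\|_{L^2(D_{3/4})}$. By interior elliptic estimates, every $v\in W^{1,2}(D)$ with $\Delta v=Vv$ satisfies
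\begin{equation}\label{eq_ell}
\|v\|_{C^{1,1/2}(D_{1/2})}\le C\|v\|.
\end{equation}

\subsection{A weight of positive integral}

\begin{lemma}\label{lem_weight}
If $m$ is smaller than a universal constant, there is a function $W$, vanishing outside $D_{3/4}$, such that $|W|\le C$, $\int W\ge m/32$, and
$$
\int_DWv^2+\frac m{128}\|v\|^2\le|\nabla v(0)|^2
$$
for all $v\in W^{1,2}(D)$ with $\Delta v=Vv$.
\end{lemma}

\begin{proof}
Fix smooth radial functions $\zeta_\pm\ge0$ such that $\zeta_+$ is supported in $D_{1/12}$ with $\int\zeta_+=2$, and $\zeta_-$ is supported in $\{1/4<|x|<1/3\}$ with $\int\zeta_-=1$. Let $\zeta=\zeta_+-\zeta_-$.

On $D_{1/2}$ write $v=v_0+v_1$, where $v_1$ is the Newtonian potential of $Vv\mathbf 1_{D_{1/2}}$ and $v_0$ is harmonic. By \eqref{eq_ell}, $|\nabla v_1|\le Cm\|v\|$ on $D_{1/2}$. Since $|\nabla v_0|$ is the modulus of a holomorphic function, the mean of $|\nabla v_0|^2$ over $\partial D_r$ equals $\sum_{n\ge0}\beta_nr^{2n}$, with $\beta_n\ge0$ and $\beta_0=|\nabla v_0(0)|^2$. Using $\frac12|p|^2-|q|^2\le|p+q|^2\le2|p|^2+2|q|^2$, we find
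\begin{align*}
\int\zeta|\nabla v|^2
&\le\int(2\zeta_+-\tfrac12\zeta_-)|\nabla v_0|^2+Cm^2\|v\|^2\\
&\le4\beta_0+\sum_{n\ge1}\beta_n\left(4\cdot12^{-2n}-\tfrac12\cdot4^{-2n}\right)+Cm^2\|v\|^2.
\end{align*}
Every term of the sum is non-positive, because $8\le9^n$. For small $m$ it follows that
$$
\int\zeta|\nabla v|^2\le8|\nabla v(0)|^2+Cm^2\|v\|^2\le8|\nabla v(0)|^2+\frac m{16}\|v\|^2.
$$
Testing the equation against $\zeta v$ gives $\int\zeta|\nabla v|^2=\int(V\zeta-\frac12\Delta\zeta)v^2$. Hence
$$
W=\frac18\left(V\zeta-\frac12\Delta\zeta-\frac m8\mathbf 1_{D_{3/4}}\right)
$$
satisfies the asserted inequality, and it is universally bounded. Finally, \eqref{eq_pinch} gives $\int V\zeta\ge\frac32m-m=m/2$. As $\area(D_{3/4})<2$, we get $\int W\ge m/32$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_tech}}
Choose $m_0\le\tau/4$ so that Lemma \ref{lem_weight} applies for $m\le m_0$. Put
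$$
\eps=m/C_*,\qquad t=\tau\pi\eps^2/4,\qquad\tilde V=V+tW,
$$
where $C_*$ is a large universal constant, fixed at the end. The constants $C$ below do not depend on $C_*$. For $C_*$ large we have $m/2\le\tilde V\le2m$.

Let $\nu$ be the flat area measure of $\Gamma$, normalized to have mass one, and let $a=\int_{D_\eps}\tilde V\le C\eps^2$. Define
$$
\mu'=\mu+tW\,dx\quad\text{on }\Sigma\setminus D_\eps,\qquad\mu'=a\nu\quad\text{on }\Gamma.
$$
This measure is admissible, and
$$
\mu'(\Sigma_\eps)=\mu(\Sigma)+t\int W\ge\mu(\Sigma)+c_0m^3
$$
with $c_0=\tau\pi/(128C_*^2)$. It remains to construct a linear map $T\colon W^{1,2}(\Sigma_\eps)\to W^{1,2}(\Sigma)$ with
\begin{equation}\label{eq_goal}
Q_\mu(Tu)\le Q_{\mu'}(u).
\end{equation}
Indeed, $T$ then maps every subspace on which $Q_{\mu'}$ is negative definite injectively to one on which $Q_\mu$ is negative definite.

\smallskip
\textsc{Step 1:} \textit{The map $T$.}
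Given $u\in W^{1,2}(\Sigma_\eps)$, let $\tilde u\in W^{1,2}(\Sigma)$ agree with $u$ outside $D_\eps$ and be harmonic in $D_\eps$. The first Dirichlet eigenvalue of $D$ exceeds $1$. So on $D$ there is a unique decomposition
$$
\tilde u=v+w,\qquad\Delta v=Vv,\qquad w\in W^{1,2}_0(D).
$$
Extend $w$ by zero and set $Tu=\tilde u-w$. We write
$$
X=\int_\Gamma|\nabla u|^2,\qquad Z=\int_D|\nabla w|^2.
$$
Then $\int w^2\le Z$, and by the equation for $v$,
$$
Q_\mu(\tilde u)=Q_\mu(Tu)+Q_\mu(w)\ge Q_\mu(Tu)+(1-m)Z.
$$
From now on $e_1,e_2$ are evaluated on traces on $\partial D_\eps$. The definition of $\mu'$ gives
\begin{equation}\label{eq_split}
Q_{\mu'}(u)-Q_\mu(Tu)\ge(1-m)Z+I_1+I_2-t\int W\tilde u^2,
\end{equation}
where
$$
I_1=X-e_1(\tilde u)-e_2(\tilde u),\qquad I_2=\int_{D_\eps}\tilde V\tilde u^2-a\int_\Gamma u^2\,d\nu.
$$

\smallskip
\textsc{Step 2:} \textit{The change in energy.}
By Lemma \ref{lem_cap} and Young's inequality,
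\begin{align*}
I_1&\ge\tau X+\tau e_1(v+w)-(1-\tau)e_2(v+w)\\
&\ge\tau X+\tfrac\tau2e_1(v)-\tau e_1(w)-(1-\tfrac\tau2)e_2(w)-Ce_2(v).
\end{align*}
We have $e_1(w)+e_2(w)\le Z$ and $\tau\le1-\tau/2$. By \eqref{eq_ell}, the difference between $v$ and its first order Taylor polynomial at $0$ has energy at most $C\eps^3\|v\|^2$ in $D_\eps$. This polynomial has $e_1=\pi\eps^2|\nabla v(0)|^2$ and $e_2=0$. Therefore
$$
e_1(v)\ge\tfrac\pi2\eps^2|\nabla v(0)|^2-C\eps^3\|v\|^2,\qquad e_2(v)\le C\eps^3\|v\|^2,
$$
and we obtain
\begin{equation}\label{eq_I1}
I_1\ge\tau X+t|\nabla v(0)|^2-(1-\tfrac\tau2)Z-C\eps^3\|v\|^2.
\end{equation}

\smallskip
\textsc{Step 3:} \textit{The change in the measure.}
Let $\bar u$ be the mean of $u$ over the seam $\partial D_\eps$. Lemma \ref{lem_cap} gives $\int_{D_\eps}|\nabla\tilde u|^2\le CX$. By the Poincar\'e inequalities on $D_\eps$ and on $\Gamma$, and since $m/2\le\tilde V\le2m$,
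$$
\frac1a\int_{D_\eps}\tilde V(\tilde u-\bar u)^2+\int_\Gamma(u-\bar u)^2\,d\nu\le CX.
$$
The two measures in $I_2$ have the same mass, so the terms $a\bar u^2$ cancel. For $C_*$ large this leaves
$$
|I_2|\le C\eps^2\big(|\bar u|\sqrt X+X\big)\le\tau X+C\eps^4\bar u^2.
$$
Integrating $\partial_rw$ along rays shows that the square of the mean of $w$ over $\partial D_\eps$ is at most $\log(1/\eps)Z$. Together with \eqref{eq_ell} this gives $\bar u^2\le C\|v\|^2+C\log(1/\eps)Z$. Thus
\begin{equation}\label{eq_I2}
|I_2|\le\tau X+C\eps^3(\|v\|^2+Z).
\end{equation}
Next, $W$ is bounded and vanishes outside $D_{3/4}$, so
\begin{equation}\label{eq_I3}
t\int W\tilde u^2-t\int Wv^2\le C\eps^2\big(\|v\|\sqrt Z+Z\big)\le C\eps^3\|v\|^2+C\eps Z.
\end{equation}

\smallskip
\textsc{Step 4:} \textit{Conclusion.}
Insert \eqref{eq_I1}--\eqref{eq_I3} into \eqref{eq_split} and apply Lemma \ref{lem_weight}. The result is
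$$
Q_{\mu'}(u)-Q_\mu(Tu)\ge\left(\frac\tau2-m-C\eps\right)Z+\eps^2\left(\frac{\tau\pi m}{512}-C\eps\right)\|v\|^2.
$$
Since $m\le\tau/4$ and $\eps=m/C_*$, both coefficients are positive once $C_*$ is large. This proves \eqref{eq_goal}. \qed

\section{Finding a disc of definite mass}\label{sec_disc}

To obtain a uniform gain from Theorem \ref{thm_tech} we need \eqref{eq_pinch} with $m$ bounded below. The first step shows that a measure which is small on all conformal discs has small total mass.

\begin{lemma}\label{lem_heavy}
Let $\mu$ have continuous density and $\ind\mu\le k$, where $k\ge1$. Suppose that $V(0)\le\delta\le1$ for every conformal disc. Then
$$
\mu(\Sigma)\le C\sqrt\delta\,(|\chi(\Sigma)|+k).
$$
\end{lemma}

\begin{proof}
First consider an open set $\Omega\subset\Sigma$ that is conformal to a flat cylinder of circumference $\ell\le2\pi$, and on which the density with respect to the flat metric is at most $\delta$. We claim that
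\begin{equation}\label{eq_cyl}
\mu(\Omega)\le9\pi\sqrt\delta\,(1+\ind(\mu,\Omega)).
\end{equation}
Cut $\Omega$ along parallel circles into $n$ consecutive pieces of mass $s=3\pi\sqrt\delta$ and a remainder of mass less than $s$. Each of the $n$ pieces has length at least $s/(\ell\delta)$. Given three consecutive pieces, take the function that is $1$ on the middle one and decreases linearly to $0$ across the other two. Its energy is at most $2\ell^2\delta/s\le8\pi^2\delta/s<s$, so $Q_\mu$ is negative on it. Hence $\ind(\mu,\Omega)\ge\lfloor n/3\rfloor$. As $\mu(\Omega)\le(n+1)s$, this gives \eqref{eq_cyl}.

Now let $h\in\cC$ have constant curvature $1$, $0$ or $-1$. At a point where the injectivity radius of $h$ is at least $r\le1$, the hypothesis bounds the density of $\mu$ with respect to $h$ by $C\delta/r^2$. This settles the case of curvature $1$.

If $h$ is flat, scale it so that the shortest closed geodesic has length $\pi$. Every point is then the center of an embedded closed unit disc, so the density is at most $\delta$. After removing at most two closed geodesics, the torus or Klein bottle becomes a flat cylinder of circumference $\pi$ or $2\pi$. Now \eqref{eq_cyl} applies.

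If $h$ is hyperbolic, we use the collar theorem \cite[Chapter 4]{buser}, applied on the orientation cover if $\Sigma$ is non-orientable. It provides at most $C|\chi(\Sigma)|$ disjoint open sets, outside of which the injectivity radius is at least a universal $r_0>0$. Each of them is conformal to some $\Sph^1\times(-L,L)$ or to its quotient by $(\theta,s)\mapsto(\theta+\pi,-s)$. Shortening the collars and decreasing $r_0$, we may assume that these identifications extend to embeddings with $L+2$ in place of $L$. Then the flat density on each set is at most $\delta$. Each set is a cylinder of circumference $2\pi$, after removing the core in the case of a quotient. By \eqref{eq_cyl} and \eqref{eq_add}, their total mass is at most $C\sqrt\delta(|\chi(\Sigma)|+k)$. The complement has mass at most $C\delta\area(\Sigma,h)\le C\delta|\chi(\Sigma)|$.
\end{proof}

\begin{prop}\label{prop_disc}
For every $c_1>0$ there is $m=m(c_1)\in(0,m_0]$ with the following property. Let $\Phi\colon\Sigma\to\Sph^N$ be harmonic, and suppose that $\mu=|d\Phi|^2dv$ satisfies $\ind\mu\le k$ and $\mu(\Sigma)\ge c_1(|\chi(\Sigma)|+k)$. Then \eqref{eq_pinch} holds on some conformal disc.
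\end{prop}

\begin{proof}
By Lemma \ref{lem_heavy} there are $\delta=\delta(c_1)\in(0,1]$ and a conformal disc with $V(0)>\delta$. Let $x_*$ maximize $(1-|x|)^2V(x)$ on $\overline D$, and put $r=(1-|x_*|)/2$. Then $r^2V(x_*)>\delta/4$, and $V\le4V(x_*)$ on the disc of radius $r$ about $x_*$. Choose $s<r$ with $s^2V(x_*)=\delta/4$, and rescale the disc of radius $s$ about $x_*$ to unit size. In the new conformal disc we have
$$
V(0)=\delta/4,\qquad V=|d\Phi|^2\le1,\qquad\Delta\Phi=V\Phi.
$$
For every unit vector $e\in\IR^{N+1}$, the function $\langle\Phi,e\rangle$ and its Laplacian are bounded by $1$. Hence its $C^{1,1/2}(D_{1/2})$-norm is at most $C$. Taking the supremum over $e$ gives $|d\Phi(x)-d\Phi(0)|\le C|x|^{1/2}$ on $D_{1/2}$, with $C$ independent of $N$. Consequently $|V-\delta/4|\le\delta/32$ on $\overline D_\rho$ for some $\rho=\rho(\delta)$. We may assume that $m=9\delta\rho^2/32\le m_0$. After rescaling $D_\rho$ to unit size, the density lies in $[\frac79m,m]$.
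\end{proof}

\section{Upper bounds for the mass}\label{sec_upper}

In this section $h$ is a hyperbolic metric on the closed surface $\Sigma$, and $\mu$ is admissible with $\ind\mu\le k$, where $k\ge1$. Balls, gradients and unmarked integrals refer to $h$. No assumption is made on the injectivity radius. Every ball in $\Sigma$ is the image of a ball in $\IH^2$ under a $1$-Lipschitz map, so upper bounds for areas and covering numbers pass from $\IH^2$ to $\Sigma$.

\subsection{The mass of a small set}
We use the following theorem of Grigor'yan, Netrusov and Yau \cite[Theorem 1.1]{GNY}. Let $Y$ be a compact metric space in which every ball is covered by $N$ balls of half the radius, and let $\nu$ be a finite non-atomic measure on $Y$. Then for every $n$ there are $n$ annuli $\{r_i\le d(\cdot,a_i)<R_i\}$, each of measure at least $c(N)\nu(Y)/n$, such that the annuli $\{r_i/2\le d(\cdot,a_i)<2R_i\}$ are pairwise disjoint.

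\begin{lemma}\label{lem_mass}
If a Borel set $U\subset\Sigma$ is covered by $n$ balls of radius $1$, then $\mu(U)\le C(n+k)$.
\end{lemma}

\begin{proof}
We first show that for all $x\in\Sigma$,
\begin{equation}\label{eq_locmass}
\mu(B(x,1/2))\le C\big(1+\ind(\mu,B(x,1))\big).
\end{equation}
Apply the quoted theorem to $Y=\overline{B(x,1)}$, with the distance of $\Sigma$, and to the restriction $\nu$ of $\mu$ to $B(x,1/2)$. The covering constant $N$ is universal. We ask for $p=1+\ind(\mu,B(x,1))$ annuli.

Let $u_i$ be the piecewise linear function of $d(\cdot,a_i)$ that equals $1$ on the $i$-th annulus and vanishes outside the enlarged one. Let $0\le\eta\le1$ be a $2$-Lipschitz function that equals $1$ on $B(x,1/2)$ and vanishes outside $B(x,1)$. A ball of any radius $s$ meets $Y$ in area at most $Cs^2$, so $\int|\nabla(\eta u_i)|^2\le C$. The $p$ functions $\eta u_i$ are positive on pairwise disjoint sets, so $Q_\mu$ cannot be negative on all of them. Hence $c(N)\nu(Y)/p\le C$, which is \eqref{eq_locmass}.

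Now take a maximal $1/2$-separated subset $\{x_j\}$ of $U$. It has at most $Cn$ elements, and the balls $B(x_j,1/2)$ cover $U$. Each $B(x_j,1)$ meets at most $C$ of the others, so these balls split into at most $C$ families of pairwise disjoint balls. By \eqref{eq_add}, $\sum_j\ind(\mu,B(x_j,1))\le Ck$. Summing \eqref{eq_locmass} finishes the proof.
\end{proof}

\subsection{The main estimate}

\begin{prop}\label{prop_upper}
For every $R\ge1$ and every Lipschitz function $w\colon\Sigma\to[0,2]$,
$$
\int w^2\,d\mu\le\left(\frac14+\frac{\pi^2}{R^2}\right)\int w^2+\int|\nabla w|^2+Cke^{3R}.
$$
\end{prop}

\begin{proof}
\textsc{Step 1:} \textit{The test functions.}
Let $\lambda(R)$ be the first Dirichlet eigenvalue of a ball of radius $R$ in $\IH^2$. Let $\varphi(r)$ be the corresponding radial eigenfunction, normalized in $L^2$ and extended by zero. For $q(r)=\sin(\pi r/R)$, integration by parts gives
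$$
\int_0^R\left|\left(\frac q{\sqrt{\sinh r}}\right)'\right|^2\sinh r\,dr=\int_0^R\left(q'^2+\frac{q^2}4-\frac{q^2}{4\sinh^2r}\right)dr.
$$
Hence $\lambda(R)\le1/4+\pi^2/R^2$.

Let $\Pi\colon\IH^2\to\Sigma$ be the universal covering. For $x,y\in\Sigma$ and a lift $\tilde x$ of $x$, put
$$
f_y(x)=\Bigg(\sum_{z\in\Pi^{-1}(y)}\varphi(d(\tilde x,z))^2\Bigg)^{1/2}.
$$
This does not depend on the lift. The function $f_y$ is Lipschitz and vanishes outside $B(y,R)$. By the Cauchy--Schwarz inequality, $|\nabla f_y|^2\le\sum_z\varphi'(d(\tilde x,z))^2$ almost everywhere. Unfolding the integrals over $y$ to $\IH^2$ gives
$$
\int_\Sigma f_y(x)^2\,dy=1,\qquad\int_\Sigma|\nabla f_y(x)|^2\,dy\le\lambda(R)
$$
for almost every $x$. The first identity implies $\int_\Sigma f_y\nabla f_y\,dy=0$. Therefore
\begin{equation}\label{eq_avg}
\int_\Sigma\int_\Sigma|\nabla(wf_y)|^2\,dx\,dy\le\lambda(R)\int w^2+\int|\nabla w|^2.
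\end{equation}

\smallskip
\textsc{Step 2:} \textit{Removing the negative directions.}
Choose a maximal family of pairwise disjoint balls $B(y_i,R)$ with $\ind(\mu,B(y_i,R))\ge1$. By \eqref{eq_add} it has at most $k$ members. Set
$$
G=\Sigma\setminus\bigcup_iB(y_i,2R),\qquad U=\bigcup_iB(y_i,3R).
$$
If $y\in G$, then $\ind(\mu,B(y,R))=0$ by maximality, so $Q_\mu(wf_y)\ge0$. If $x\notin U$, then $f_y(x)=0$ for all $y\notin G$, so $\int_Gf_y(x)^2\,dy=1$. It follows that
$$
\int_{\Sigma\setminus U}w^2\,d\mu\le\int_G\int_\Sigma(wf_y)^2\,d\mu\,dy\le\int_G\int_\Sigma|\nabla(wf_y)|^2\,dx\,dy.
$$
The right hand side is bounded by \eqref{eq_avg}. Finally, $U$ is covered by $Cke^{3R}$ unit balls, so Lemma \ref{lem_mass} gives $\int_Uw^2\,d\mu\le Cke^{3R}$.
\end{proof}

Suppose that $s=|\chi(\Sigma)|/k\ge2$, and take $R=1+\frac14\log s$. Then $ke^{3R}\le C|\chi(\Sigma)|s^{-1/4}$. Since $\area(\Sigma,h)=2\pi|\chi(\Sigma)|$, we obtain
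\begin{equation}\label{eq_weighted}
\int w^2\,d\mu\le\frac14\int w^2+\int|\nabla w|^2+\frac{C|\chi(\Sigma)|}{\log^2s}
\end{equation}
for all $w$ as in Proposition \ref{prop_upper}.

\section{Proofs of the main results}\label{sec_proofs}

\subsection{The average gain and the uniform gain}

\begin{proof}[Proof of Theorem \ref{thm_asymp}]
Inequality \eqref{eq_upper} is \eqref{eq_weighted} with $w=1$ and $\mu=\lambda_k(\Sigma,g)\,dv_g$.

For the lower bound, recall that the supremum of $\lambda_1$ over the hyperbolic metrics on $\Sigma_\gamma$ tends to $1/4$ as $\gamma\to\infty$ (\cite{HM}; see also \cite{WZZ} for the statement along all genera). Thus $\Lambda_1(\Sigma_\gamma)\ge(\pi-o(1))\gamma$. Every non-orientable surface is obtained from some $\Sigma_\gamma$ by attaching one or two cross caps, and this does not decrease $\Lambda_1$. Indeed, for a smooth metric, \eqref{eq_pinch} holds with some small $m$ on a sufficiently small conformal disc, so Theorem \ref{thm_tech} and Lemma \ref{lem_index} apply. Hence
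\begin{equation}\label{eq_lower}
\Lambda_k(\Sigma)\ge\Lambda_1(\Sigma)\ge\left(\tfrac\pi2-o(1)\right)|\chi(\Sigma)|
\end{equation}
as $|\chi(\Sigma)|\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By \eqref{eq_CES} we have $\Lambda_k(\Sigma)\ge8\pi k$. Together with \eqref{eq_lower}, this gives a universal $c_1>0$ such that
$$
\Lambda_k(\Sigma)\ge2c_1(|\chi(\Sigma)|+k)
$$
for all $\Sigma$ and $k$. Let $m=m(c_1)$ be given by Proposition \ref{prop_disc}, and put $c=c_0m^3$.

We argue by induction on $k$. It suffices to prove $\Lambda_k(\Sigma')\ge\Lambda_k(\Sigma,\cC)+c$ for every conformal class with $\Lambda_k(\Sigma,\cC)\ge c_1(|\chi(\Sigma)|+k)$. We distinguish the two cases of Theorem \ref{thm_conf}.

Suppose that $\Lambda_k(\Sigma,\cC)$ is the mass of a measure $\mu=|d\Phi|^2dv$ with $\Phi$ harmonic and $\ind\mu\le k$. This is always the case for $k=1$. By Proposition \ref{prop_disc} and Theorem \ref{thm_tech}, there are a conformal class on $\Sigma'$ and an admissible measure $\mu'$ with $\ind\mu'\le k$ and mass at least $\Lambda_k(\Sigma,\cC)+c$. Lemma \ref{lem_index} gives the claim.

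Otherwise $k\ge2$ and $\Lambda_k(\Sigma,\cC)=\Lambda_{k-1}(\Sigma,\cC)+8\pi$. Then \eqref{eq_CES} on $\Sigma'$ and the induction hypothesis give
$$
\Lambda_k(\Sigma')\ge\Lambda_{k-1}(\Sigma')+8\pi\ge\Lambda_{k-1}(\Sigma)+c+8\pi\ge\Lambda_k(\Sigma,\cC)+c.
$$
The last assertion of the theorem follows because $\bar\lambda_k(\Sigma,g)\le\Lambda_k(\Sigma)$ also for metrics with conical singularities, by Lemma \ref{lem_index}.
\end{proof}

\subsection{Removing a handle}

\begin{proof}[Proof of Theorem \ref{thm_log}]
Let $g$ be a smooth metric on $\Sigma=\Sigma_{\gamma+1}$, let $h$ be the conformal hyperbolic metric, and write $\mu=\lambda_k(\Sigma,g)\,dv_g=V\,dv_h$. There is a non-separating simple closed $h$-geodesic $\sigma$ of length at most $C(1+\log\gamma)$ \cite{BS}. Cutting along $\sigma$ and attaching two discs, we embed $\Omega=\{d(\cdot,\sigma)>1\}$ conformally in a closed surface of genus $\gamma$.

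Let $\eta=\min\{1,(d(\cdot,\sigma)-2)_+\}\in W^{1,2}_0(\Omega)$. The $3$-neighborhood of $\sigma$ is covered by $C(1+\log\gamma)$ unit balls. By Lemma \ref{lem_mass},
\begin{equation}\label{eq_eta}
-Q_\mu(\eta)\ge\mu(\Sigma)-C(k+\log\gamma).
\end{equation}
Put $A=\max V$, fix $p>1$, and minimize
$$
J(w)=Q_\mu(w)+\frac Ap\int|w|^{2p}\,dv_h
$$
over $W^{1,2}_0(\Omega)$. Replacing $w$ by $\min\{|w|,1\}$ does not increase $J$. So there is a minimizer with $0\le w\le1$. It satisfies $Q_\mu(w,\phi)=-A\int w^{2p-1}\phi\,dv_h$ for all $\phi\in W^{1,2}_0(\Omega)$.

Regard $\mu'=Aw^{2p}\,dv_h$, extended by zero, as an admissible measure on $\Sigma_\gamma$. For every smooth function $u$ on $\Sigma_\gamma$,
$$
Q_\mu(wu)=\int w^2|\nabla u|^2+Q_\mu(w,wu^2)\le Q_{\mu'}(u).
$$
Hence $\ind\mu'\le k$. By Lemma \ref{lem_index},
$$
\Lambda_k(\Sigma_\gamma)\ge\mu'(\Sigma_\gamma)=-Q_\mu(w)\ge-J(w)\ge-J(\eta)\ge-Q_\mu(\eta)-\frac Ap\area(\Sigma,h).
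$$
Let $p\to\infty$, use \eqref{eq_eta}, and take the supremum over $g$.
\end{proof}

\subsection{Maximizing metrics of large genus}

\begin{proof}[Proof of Theorem \ref{thm_stab}]
Write $\lambda_{k_j}(S_j,g_j)\,dv_{g_j}=V_j\,dv_{h_j}$ and $A_j=\area(S_j,h_j)=2\pi|\chi(S_j)|$. By assumption, $\int V_j=A_j/4+o(A_j)$. For $0<t<1/2$ and $\psi$ as in the statement, apply \eqref{eq_weighted} to $w=\sqrt{1\pm t\psi}$. Since $|\nabla w|^2\le t^2$, we get
$$
\pm t\int\psi\,(V_j-\tfrac14)\le t^2A_j+o(A_j),
$$
uniformly in $\psi$. Divide by $tA_j$, and let first $j\to\infty$ and then $t\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_dim}]
Suppose that there are surfaces $S_j$ with $|\chi(S_j)|\to\infty$ and branched minimal immersions $\Phi_j\colon S_j\to\Sph^N$ by first eigenfunctions that induce maximizing metrics. By Theorem \ref{thm_asymp}, Theorem \ref{thm_stab} applies with $k_j=1$. In the notation of its proof, $V_j=|d\Phi_j|^2_{h_j}$.

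Fix a frame in $\IH^2$. Each orthonormal frame $\xi$ of $(S_j,h_j)$ then determines a locally isometric covering $\Pi_\xi\colon\IH^2\to S_j$. Let $d\xi$ be the Haar probability measure on the frame bundle. For fixed $z\in\IH^2$, the point $\Pi_\xi(z)$ is uniformly distributed in $S_j$. Given $\phi\in C_c^\infty(\IH^2)$, put
$$
E_j(\xi)=\int_{\IH^2}\phi\cdot(V_j\circ\Pi_\xi-\tfrac14),\qquad
\psi_j(x)=A_j\int\operatorname{sgn}E_j(\xi)\sum_{z\in\Pi_\xi^{-1}(x)}\phi(z)\,d\xi.
$$
The uniform distribution implies $|\psi_j|\le\|\phi\|_{L^1}$ and $|\nabla\psi_j|\le\|\nabla\phi\|_{L^1}$. By Theorem \ref{thm_stab},
$$
\int|E_j|\,d\xi=\frac1{A_j}\int_{S_j}\psi_j\,(V_j-\tfrac14)\to0.
$$
Apply this to a countable family of functions $\phi$ that is uniformly dense in $C_c(B)$ for each ball $B$ of an exhaustion of $\IH^2$ and contains a non-negative cut-off function for each $B$. A diagonal argument gives frames $\xi_j$ such that $V_j\circ\Pi_{\xi_j}\to1/4$ weakly as measures on $\IH^2$.

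The maps $\Phi_j\circ\Pi_{\xi_j}$ are weakly conformal and harmonic, and their energy measures converge to a measure without atoms. By the small energy regularity theorem of Sacks and Uhlenbeck \cite{SU}, a subsequence converges smoothly on compact sets. The limit $\Phi\colon\IH^2\to\Sph^N$ is conformal and harmonic with $|d\Phi|^2=1/4$. It is therefore a minimal immersion whose induced metric has constant curvature $-8$. This contradicts Bryant's theorem \cite{bryant} that $\Sph^N$ contains no minimal surface of constant negative curvature, even locally.

The statement on multiplicities follows, since every maximizing metric is, up to scaling, induced by a branched minimal immersion by first eigenfunctions \cite{nad,pet14}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem_index}}\label{sec_app}

Fix a smooth metric $g\in\cC$ and write $\mu=V\,dv_g$. We may assume $\mu\ne0$. By the spectral theorem for $\Delta_g-V$, there is a subspace $H\subset W^{1,2}(\Sigma)$ of codimension $k$ on which $Q_\mu\ge0$. The Sobolev and Poincar\'e inequalities give a constant $K=K(g,\mu)$ such that, for $u\in H$,
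$$
\|u\|_{L^4}^2\le K\left(\int|\nabla u|^2+\int u^2\,d\mu\right)\le2K\int|\nabla u|^2.
$$
Take smooth positive functions $V_j\to V$ in $L^2$. For $u\in H$ we get
$$
\int V_ju^2\,dv_g\le\big(1+2K\|V_j-V\|_{L^2}\big)\int|\nabla u|^2.
$$
By the max-min principle, $\liminf_j\lambda_k(\Sigma,V_jg)\ge1$. Since $\area(\Sigma,V_jg)\to\mu(\Sigma)$, the lemma follows. \qed

\end{document}
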